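\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\epsilon}
\newcommand{\dsum}{\sideset{}{^*}\sum}
\allowdisplaybreaks

\begin{document}

\title{Model-Free Inference for Spiked Eigenstructure of Covariance and Correlation Matrices down to the Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the dimension is proportional to the sample size, inference for principal components has relied on a structural model, such as independent components or an elliptical law, to determine the bias of the sample eigenstructure. We show that no such model is needed. We assume independent, identically distributed observations whose one-dimensional projections have bounded moments of some order above eight. The dependence between coordinates and the bulk spectrum are otherwise arbitrary. We estimate spikes and eigenspace projections, of both the covariance and the correlation matrix, by averaging over cycles of distinct observations. The estimators are $\sqrt n$-consistent and asymptotically normal whenever an explicit integral operator has norm below one. Under independent components this is the Baik--Ben Arous--P\'ech\'e condition, and the spike estimator has the same asymptotic variance as the model-based one. The condition is sharp: for Gaussian laws with arbitrary bounded stochastic volatilities, consistent estimation of the leading spike is impossible once the norm exceeds one. A consistent variance estimator yields model-free one-sample and two-sample tests.
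\end{abstract}

\section{Introduction}

\subsection{Spiked eigenstructure inference in high-dimensional PCA}

Let $x_1,\ldots,x_n$ be independent copies of a centered vector $x\in\mathbb R^p$ with covariance matrix $\Sigma$ and correlation matrix $R$. Principal component analysis (PCA) asks for the leading eigenvalues and eigenvectors of one of these matrices. If $p/n$ tends to a positive constant, their sample versions are inconsistent. An isolated population eigenvalue, or spike, produces an outlying sample eigenvalue only above a phase transition. Even then the outlier is shifted and its eigenvector is rotated \cite{BBP,BS,Paul,BY}.

Random matrix theory computes these distortions, and inference proceeds by inverting them \cite{BD,Bao}. Yin and Zhou \cite{YZ} carry out this program for covariance and correlation matrices with a general bulk spectrum. They assume that $x=\Gamma z$, where $z$ has independent coordinates, and obtain tests for a principal direction and for the equality of two spikes.

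\subsection{Covariance PCA, correlation PCA, and the role of the model}

The distortions are not determined by $\Sigma$. They depend on the joint law of the coordinates, through quadratic forms such as $\|x\|^2/p$ \cite{EK,Yaskov}. These forms are nearly constant under independent components. They are not constant for mixtures of populations, or for returns whose volatilities move together by sector.

An extreme example shows what can go wrong. Let $x=\xi z$ with $z\sim N(0,\diag(\alpha,1,\ldots,1))$, and let $\xi^2$ be independent of $z$ and equal to $0$ or $2$ with equal probability. Suppose $p/n\to y$ and $\alpha>1+\sqrt{2y}$. The classical results, applied to the nonzero observations, show that the top sample eigenvalue tends to $\lambda=\alpha+2y\alpha/(\alpha-1)$. They also show that the Stieltjes-transform estimator of \cite{BD,YZ} tends to the harmonic mean of $\alpha$ and $\lambda$. A wrong model thus gives an inconsistent estimator.

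Normalization adds a second difficulty. Even when the model is correct, the limiting variances for correlation PCA involve the fourth cumulant and the factor $\Gamma$ itself. For this reason \cite{YZ} fixes a square root of $R$, imposes further structure on it, and lists non-Gaussian calibration as an open problem.

We therefore ask whether spikes and principal directions admit $\sqrt n$-inference with no structural model at all, and where the phase transition then lies.

\subsection{Related work and the gap in the literature}

Besides \cite{YZ}, the correlation case is treated in \cite{MJ} for a special bulk. Recent work replaces independent components by other structures. Local laws hold for non-separable models and under concentration of quadratic forms \cite{FMPW,MM}, and eigenspace tests are available for elliptical laws \cite{WYH,XWF}. For Gaussian data, \cite{KLN} estimates linear forms of eigenvectors efficiently when the effective rank is $o(n)$, and at rate $\sqrt n$ when it is a small multiple of $n$. Higher-order $U$-statistics are a general tool for removing bias \cite{Robins,CK}. We know of no result that gives a limit law, for arbitrary dependence, throughout the range in which a spike can be estimated.

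Our estimators build on known ideas. Kong and Valiant \cite{KV} used cycles of distinct observations to estimate $\tr\,\Sigma^k$ without bias. Cycle counts, self-avoiding walks and non-backtracking walks reach the detection thresholds of block models and spiked Wigner models \cite{MNS,BLM,HS,DHS}. Those analyses use independence between matrix entries, which is not available here. Our lower bound uses the second moment method, as in \cite{PWBM}. For Gaussian data with identity bulk, undetectability below the transition is due to \cite{OMH}.

\subsection{Our contributions and organization}

First, we construct estimators of simple spikes and their eigenspace projections and prove central limit theorems for them. The results cover covariance and correlation matrices and need no assumption on the form of the dependence.

Second, we identify the phase transition. It is located where the integral operator in \eqref{eq:K} has norm one. The central limit theorems hold on one side, and we prove an impossibility theorem on the other.

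Third, we estimate the limiting variances consistently. Under our moment condition this solves the calibration problem of \cite{YZ}, for the new estimators and in a much larger class of distributions.

Section \ref{s:model} gives the assumptions and estimators. Section \ref{s:theory} states the asymptotic theory, Section \ref{s:app} develops the tests, and Section \ref{s:disc} discusses limitations. All proofs are in the supplementary material at the end.

\section{Model setup and inferential targets}\label{s:model}

We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_r$ for $L^r$ norms. The $i$th coordinate of $x$ is $x(i)$, and $x'$ is an independent copy of $x$. Sums $\sum^*$ run over distinct indices, and $(n)_j=n(n-1)\cdots(n-j+1)$. The law $P$ of $x$ depends on $n$.

\subsection{Spiked covariance and correlation structure}

Let $\alpha_1\ge\cdots\ge\alpha_p$ be the eigenvalues of $\Sigma$, with orthonormal eigenvectors $v_i$. Fix an index $s$ and put
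\[
\alpha=\alpha_s,\qquad v=v_s,\qquad \Pi=vv^\top,\qquad Q=\sum_{i\ne s}\frac{v_iv_i^\top}{\alpha-\alpha_i}.
\]
Define a self-adjoint operator on $L^2(P)$ by
\begin{equation}\label{eq:K}
(\K f)(x)=\frac1n\,\E_{x'}\big[(x^\top Qx')^2f(x')\big],\qquad \rho_n=\|\K\|.
\end{equation}
The constants in the following assumptions do not depend on $n$.
\begin{itemize}
\item {\bf A1 (Moments):} $\E x=0$ and, for some $\nu>8$, $\E|u^\top x|^\nu\le C_0$ for all unit vectors $u$.
\item {\bf A2 (Dimension):} $p\le C_0n$.
\item {\bf A3 (Gaps):} $\alpha_r-\alpha_{r+1}\ge d>0$ for $1\le r\le s$.
\item {\bf A4 (Threshold):} $\rho_n\le\rho_0<1$.
\end{itemize}
For correlation PCA, we replace $x$ by $\diag(\Sigma)^{-1/2}x$, and hence $\Sigma$ by $R$, in all of these definitions and assumptions. The bulk spectrum need not converge.

The targets are the spike $\alpha$ and the projection
\[
\theta=\tr(B\Pi),
\]
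where $B$ is a given real symmetric matrix with $\|B\|\le1$. The choice $B=\mathcal P\mathcal P^\top$ gives $(\mathcal P^\top v)^2$. A coordinate projector gives the share of the loading carried by a group of variables.

\subsection{Cycle estimators}

Put $M_0=I$ and
\[
M_l=\frac1{(n)_l}\dsum_{a_1,\ldots,a_l}x_{a_1}x_{a_1}^\top\, x_{a_2}x_{a_2}^\top\cdots x_{a_l}x_{a_l}^\top .
\]
Then $\E M_l=\Sigma^l$ for every $P$. For a polynomial $g(z)=\sum_lg_lz^l$, write $M[g]=\sum_lg_lM_l$. We take $g=\chi^k$, where
\[
\chi(z)=z\quad\text{if }s=1,\qquad \chi(z)=z^{\ell_0}\prod_{r<s}(z-t_r)\quad\text{if }s>1,
\]
and
\[
|t_r-\alpha_r|\le\eta_0,\qquad C_1\log n\le k\le\log^2n .
\]
Here $\ell_0$ is large, $\eta_0$ is small and $C_1$ is large. They are chosen in this order and depend only on $s$ and the constants in A1--A4. The covariance estimators are
\begin{equation}\label{eq:est}
\widehat\alpha=\frac{\tr\, M[zg]}{\tr\, M[g]},\qquad \widehat\theta=\frac{\tr(BM[g])}{\tr\, M[g]}.
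\end{equation}
For the leading spike, $\widehat\alpha=\tr M_{k+1}/\tr M_k$. The choice $k=\lfloor\log^2n\rfloor$ then needs no knowledge of the constants.

For correlation PCA, split the sample into $L=\lceil\log n\rceil$ folds $F_1,\ldots,F_L$ whose sizes differ by at most one. For each $l$, divide every coordinate by its root mean square over $F_l$, and compute \eqref{eq:est} from the rescaled observations outside $F_l$. The correlation estimators are the averages of these $L$ values with weights $|F_l|/n$. An estimator is set to zero if a denominator vanishes.

\begin{rem}
For $s>1$, the $t_r$ can be found successively by rounding the estimates of $\alpha_1,\ldots,\alpha_{s-1}$ to multiples of $\eta_0$. Condition A4 passes to the larger spikes by Lemma \ref{l:rho}. With probability tending to one, $\chi$ then lies in a deterministic set of bounded cardinality. The expansion in Proposition \ref{p:exp} does not depend on $\chi$, so the results below are unchanged.
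\end{rem}

\begin{rem}
The sums can be computed by color coding \cite{AYZ,HS}. Give the observations independent uniform colors $c(a)\in\{1,\ldots,l\}$, and give the colors independent random signs $\omega_c$. With $S_\omega=n^{-1}\sum_a\omega_{c(a)}x_ax_a^\top$,
\[
M_l=\frac{n^l}{(n)_l}\,\frac{l^l}{l!}\;\E_{c,\omega}\big[\omega_1\cdots\omega_l\,S_\omega^l\big],
\]
because only products using every color once survive. We have $\|S_\omega\|\le\|S\|$, where $S$ is the sample covariance matrix. If $k=O(\log n)$ and $\|S\|$ is bounded, polynomially many draws therefore give any polynomial accuracy.
\end{rem}

\section{Model-free asymptotic theory for covariance and correlation PCA}\label{s:theory}

We call $Z_n$ asymptotically $N(0,\sigma_n^2)$ if $\E e^{itZ_n}-e^{-t^2\sigma_n^2/2}\to0$ for every $t$. All variances below are bounded. Inner products are taken in $L^2(P)$.

\subsection{Spiked eigenvalues}

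\begin{thm}\label{t:spike}
Assume A1--A4, and let $\phi(x)=(v^\top x)^2$. In the covariance case, $\sqrt n(\widehat\alpha-\alpha)$ is asymptotically $N(0,\sigma_\alpha^2)$, where
\begin{equation}\label{eq:var}
\sigma_\alpha^2=\Var\,\phi(x)+2\big\langle\phi,\K(I-\K)^{-1}\phi\big\rangle .
\end{equation}
In the correlation case the same holds with $\Var\,\phi(x)$ replaced by $\Var\{\phi(x)-\alpha\sum_iv(i)^2x(i)^2\}$.
\end{thm}

The first term of \eqref{eq:var} is the variance familiar from fixed dimension. The second is the cost of high dimension.

\subsection{Principal eigenspace projections}

For small $\ep,\ep'$ put
\[
v_\ep=v+\ep QBv,\qquad Q_\ep=Q+\ep Q(B-\theta I)Q,\qquad \phi_{\ep\ep'}(x)=(v_\ep^\top x)(v_{\ep'}^\top x).
\]
Let $\K_{\ep\ep'}$ be the operator with kernel $n^{-1}(x^\top Q_\ep x')(x^\top Q_{\ep'}x')$.

\begin{thm}\label{t:proj}
Assume A1--A4, and let $N=QB\Pi+\Pi BQ$. In the covariance case, $\sqrt n(\widehat\theta-\theta)$ is asymptotically $N(0,\sigma_\theta^2)$, where
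\[
\sigma_\theta^2=\Var(x^\top Nx)+2\,\partial_\ep\partial_{\ep'}\big\langle\phi_{\ep\ep'},\K_{\ep\ep'}(I-\K_{\ep\ep'})^{-1}\phi_{\ep\ep'}\big\rangle\Big|_{\ep=\ep'=0}.
\]
In the correlation case the same holds with $N$ replaced by $N-\diag(NR)$.
\end{thm}

\subsection{Sharpness of the threshold}

Call $P$ a \emph{volatility law} if $x=\sum_i\sqrt{w_i(\xi)}\,z_ie_i$. Here $(e_i)$ is an orthonormal basis, the $z_i$ are independent standard normal variables, $\xi$ is an arbitrary latent variable independent of them, and $C^{-1}\le w_i\le C$ for a constant $C$. This class contains all well-conditioned Gaussian laws, their bounded scale mixtures, and models with any number of dependent sector volatilities.

\begin{thm}\label{t:lower}
Let $P$ be a volatility law satisfying A2 and A3 with $s=1$, and suppose $\liminf\rho_n>1$. For every sufficiently small $\eta>0$ there are laws $P_\tau$, $\tau\in\{\pm1\}^p$, with the following properties.
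\begin{itemize}
\item[(1)] They satisfy A1--A3 with constants independent of $n$ and $\tau$. Their leading spike is $\alpha+\eta$, and their operator \eqref{eq:K} has norm at most $\rho_n+o(1)$.
\item[(2)] The mixture $2^{-p}\sum_\tau P_\tau^{\otimes n}$ is contiguous to $P^{\otimes n}$.
\end{itemize}
Consequently, every estimator $T_n$ that is consistent for $\alpha$ under $P$ satisfies
\[
\max_\tau P_\tau^{\otimes n}\big(|T_n-(\alpha+\eta)|\ge\eta/2\big)\to1 .
\]
If $\diag(\Sigma)=I$, the leading correlation spike cannot be estimated consistently either.
\end{thm}

Thus no $\rho_0>1$ can be allowed in A4, even if one asks only for consistency and ignores computation. A procedure that assumes a particular model may do better within that model. For example, the $P_\tau$ need not be elliptical when $P$ is.

\subsection{Comparison with model-based PCA}

Suppose $x$ has conditional second moment $\Sigma_\xi$ given a latent variable $\xi$, and that $\E\,\Var(x^\top Ax\mid\xi)\le C\|A\|_F^2$ for all $A$. For real $f$ we have
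\[
\langle f,\K f\rangle=n^{-1}\tr(\Omega_fQ\Omega_fQ),\qquad \Omega_f=\E[f(x)xx^\top].
\]
Moreover $\|\Omega_f\|_F\le C\sqrt n\|f\|_2$ and $\|\Omega_f-\E[f\Sigma_\xi]\|_F\le C\|f\|_2$. Hence, up to $O(n^{-1/2})$ in operator norm,
\begin{equation}\label{eq:latent}
\K\ \text{ has kernel }\ n^{-1}\tr(Q\Sigma_\xi Q\Sigma_{\xi'}).
\end{equation}
Write $\gamma=n^{-1}\sum_{i\ne s}\alpha_i^2/(\alpha-\alpha_i)^2$.

\emph{Independent components.} Let $x=\Gamma z$, where the standardized independent coordinates of $z$ have bounded $\nu$th moments and fourth cumulant $\nu_4$. Then $\rho_n=\gamma+o(1)$. Since $1-\gamma$ is the derivative $\varphi'(\alpha)$ of the usual spike map, A4 is the usual separation condition. With $u=\Gamma^\top v/\sqrt\alpha$,
\[
\sigma_\alpha^2=\frac{2\alpha^2}{1-\gamma}+\nu_4\alpha^2\sum_iu(i)^4+o(1).
\]
This is the variance of the covariance spike estimator in \cite[Section 4.2]{YZ}. When the model is true, giving it up costs nothing in either threshold or asymptotic variance.

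\emph{Common volatility.} Let $x=\xi z$ with $z\sim N(0,\Sigma)$ independent of $\xi$, $\E\xi^2=1$ and $\E\xi^4=\kappa$. Then $\rho_n=\kappa\gamma+o(1)$ and
\[
\sigma_\alpha^2=(3\kappa-1)\alpha^2+\frac{2\kappa^2\gamma}{1-\kappa\gamma}\,\alpha^2+o(1).
\]
If $\Sigma=R$ and $\max_i|v(i)|\to0$, normalization changes the first term to $2\kappa\alpha^2$. It lowers the variance by $(\kappa-1)\alpha^2$, an effect that is absent for Gaussian data.

\section{Statistical applications}\label{s:app}

Let $f$ be any of the four targets, with estimator $\widehat f$ and variance $\sigma^2$. The proofs show that $\sigma^2=\sum_{j\ge1}V_j+o(1)$, where $V_j$ is the variance of the $j$th Hoeffding component. Reducing the sample size by a factor $u$ multiplies the $j$th contribution by about $u^j$. We recover the sum by extrapolating from subsamples.

Fix $\delta>0$ with $(1+\delta)\rho_0<1$, and let the tuning constants of Section \ref{s:model} depend on $\delta$ too. For $b=1,\ldots,L$ put $u_b=1+\delta b/L$. Draw independent uniform subsets $A_b\subset\{1,\ldots,n\}$ of size $\lceil n/u_b\rceil$. Let $\widehat f(A_b)$ be the estimator computed on $A_b$ with the same $g$, and put $Y_b=n\{\widehat f(A_b)-\widehat f\}^2$. Let $\widehat c$ solve the linear program
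\begin{equation}\label{eq:lp}
\min_{c_1,\ldots,c_L\ge0}\ \max_{t\le L}\ \bigg|\frac1L\sum_{b\le t}\Big\{Y_b-\sum_{j\le L}c_j(u_b^j-1)\Big\}\bigg|,
\end{equation}
and set $\widehat\sigma^2=\sum_j\widehat c_j$.

\begin{thm}\label{t:stud}
Under A1--A4, $\widehat\sigma^2-\sigma^2\to0$ in probability. If also $\liminf\sigma^2>0$, then $\sqrt n(\widehat f-f)/\widehat\sigma$ converges in distribution to $N(0,1)$.
\end{thm}

In the two applications we assume that the relevant variances are bounded away from zero. Let $z_\beta$ be the standard normal $\beta$-quantile.

\subsection{One-sample inference for a benchmark principal direction}

To test $H_0:\Pi=v_0v_0^\top$ for a unit vector $v_0$, take $B=v_0v_0^\top$. Then $\theta=1$ under $H_0$ and $\theta<1$ otherwise. The test that rejects when
\[
\sqrt n(\widehat\theta-1)<-z_{1-\beta}\widehat\sigma
\]
has asymptotic level $\beta$. Its power tends to one whenever $\sqrt n(1-\theta)\to\infty$. For every $B$, the interval $\widehat\theta\pm z_{1-\beta/2}\widehat\sigma/\sqrt n$ has asymptotic coverage $1-\beta$.

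\subsection{Two-sample inference for a spiked eigenvalue}

Consider independent samples of sizes $n_1$ and $n_2$, each satisfying A1--A4. If the two spikes are equal, then
\[
\frac{\widehat\alpha^{(1)}-\widehat\alpha^{(2)}}{(\widehat\sigma_1^2/n_1+\widehat\sigma_2^2/n_2)^{1/2}}\ \overset{D}{\longrightarrow}\ N(0,1).
\]
The two populations may differ in bulk spectrum, tails and dependence. In particular, a change in the variability of volatility is not mistaken for a change in factor strength.

\section{Discussion}\label{s:disc}

The law of the data enters the sample eigenvalues at first order. It enters the cycle estimators only through their variance and through the threshold $\rho_n=1$. This is why inference is possible without knowing the form of the dependence.

Several limitations remain. We assume a known mean, simple spikes and more than eight moments, whereas four moments suffice in the model of \cite{YZ}. The lower bound is proved for the leading spike at volatility laws, and the critical case $\rho_n\to1$ is not treated. The estimator \eqref{eq:lp} performs an analytic continuation, and we prove only its consistency. We have not studied finite-sample performance, and both the variance estimator and the color-coding algorithm will probably need refinement for routine use.

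\appendix
\section{Supplementary Material: proofs}

Constants $c,C>0$ depend only on the constants in the assumptions and the tuning, and $n$ is large.

\subsection{Preliminaries}

By A1, $\|\Sigma\|\le C$. For a complex matrix $A$ and $2\le r\le8$,
\begin{equation}\label{eq:mom}
\|x^\top Ax'\|_{L^r(x)}\le C\|Ax'\|,\qquad \big\|\,\|Ax'\|\,\big\|_r\le C\|A\|_F,\qquad \|x^\top Ax'\|_r\le C\|A\|_F.
\end{equation}
The second bound follows from the singular value decomposition and Minkowski's inequality. Likewise, $\|x^\top Ax\|_4$ is at most $C$ times the nuclear norm of $A$.

Since $\|\E[F(x)x]\|\le C\|F\|_2$, the kernel $W_A(x,x')=x^\top Ax'/\sqrt n$ satisfies
\begin{equation}\label{eq:single}
\big|\E[F_1(x)W_A(x,x')F_2(x')]\big|\le Cn^{-1/2}\|A\|\,\|F_1\|_2\|F_2\|_2 .
\end{equation}
For bounded $\|A\|$, this kernel thus has bounded moments but small operator norm. This fact takes the place of independence between coordinates.

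We use two published results.

\emph{Finner's inequality} \cite{Finner}. Let $f_1,f_2,\ldots$ be finitely many functions of independent variables. If each variable occurs in at most $r$ of them, then $\E\prod_i|f_i|\le\prod_i\|f_i\|_r$.

\emph{The multivariate de Jong theorem} \cite{DP}. Consider finitely many degenerate $U$-statistics of fixed distinct orders in the same independent variables, each of variance one. Suppose each fourth moment tends to $3$. Suppose also that the total variance of the Hoeffding components containing any one variable tends to zero uniformly. Then the vector converges in law to a standard normal vector.

For complex symmetric $A$, let $\varrho(A)$ be the norm on $L^2(P)$ of the operator with kernel $|W_A|^2$. Thus $\rho_n=\varrho(Q)$.

\begin{lem}\label{l:rho}
(a) $|\varrho(A)-\varrho(A')|\le Cn^{-1}\|A-A'\|_F(\|A\|_F+\|A'\|_F)$.

(b) If $A$ and $A'$ are diagonal in one real orthonormal basis, with entries $|a_i'|\le a_i$, then $\varrho(A')\le\varrho(A)$.
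\end{lem}

\begin{proof}
For (a), bound the Hilbert--Schmidt norm of the difference of the kernels by \eqref{eq:mom}. For (b), the quadratic form of $|W_{A'}|^2$ at a real function $f$ is $n^{-1}\sum_{i,l}(\Omega_f)_{il}^2\,a_i'\overline{a_l'}$. Its modulus is at most the corresponding form for $A$.
\end{proof}

\subsection{A variance bound for long cycles}

Write $D_a=x_ax_a^\top-\Sigma$ and
\[
H(A_1,\ldots,A_j)=\frac1{(n)_j}\dsum_{a_1,\ldots,a_j}\tr(D_{a_1}A_1D_{a_2}A_2\cdots D_{a_j}A_j).
\]
The next lemma is the main estimate. It must have the exact exponential rate in $j$ for the theorems to reach the threshold.

\begin{lem}\label{l:cycle}
Fix $\rho\in(0,1)$. Let $A$ be complex symmetric with $\|A\|\le C$ and $\varrho(A)\le\rho$. Let $2\le j\le\log^3n$. Suppose $A_i=A$ except for $i$ in a set $\mathcal S$ of size $m$. Then
\[
\|H(A_1,\ldots,A_j)\|_2\le(Cj)^{m+1}\rho^{j/2}\prod_{i\in\mathcal S}\frac{\|A_i\|_F}{\sqrt n}.
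\]
\end{lem}

\begin{proof}
By homogeneity assume $\|A_i\|_F=\sqrt n$ for $i\in\mathcal S$. Put $\Psi=\prod_{i=1}^jW_{A_i}(x_i,x_{i+1})$, with indices modulo $j$. The kernel of $H$ is $n^{j/2}\prod_i(1-\E_{x_i})\Psi$. The operator $\prod_i(1-\E_{x_i})$ is an orthogonal projection that commutes with symmetrization, so removing it can only increase the norm of the symmetrized kernel. The variance formula for degenerate $U$-statistics gives
\begin{equation}\label{eq:perm}
\E|H|^2\le\frac{n^j}{(n)_j}\sum_{\pi}|t(\pi)|,\qquad t(\pi)=\E\big[\Psi(x_1,\ldots,x_j)\overline{\Psi(x_{\pi(1)},\ldots,x_{\pi(j)})}\big],
\end{equation}
where $\pi$ runs over permutations and $n^j/(n)_j\le2$. For $j=2$, H\"older's inequality and \eqref{eq:mom} finish the proof. Let $j\ge3$.

The two copies of $\Psi$ define two cycles on $\{1,\ldots,j\}$, with one factor for each edge. Every vertex carries four factors. Call an edge \emph{special} if its matrix has index in $\mathcal S$. Let $b$ be the number of edges of the first cycle that are absent from the second.

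At most $2j(2j^2)^b$ permutations have a given $b$. Indeed, there are at most $j^b$ ways to delete the edges, at most $(2j)^b$ ways to order and orient the resulting paths, and $2j$ ways to label the new cycle. We claim that
\begin{equation}\label{eq:t}
|t(\pi)|\le C^{b+m+1}\rho^j\,n^{-(b-m)_+/32}.
\end{equation}

\emph{Step 1: unshared edges.} At least $b-m$ edges of the first cycle are neither special nor shared with the second. Among them choose greedily a set $\mathcal M$ such that no two of its edges meet or are joined by an edge of either cycle. Each choice excludes at most $16$ candidates, so $|\mathcal M|\ge(b-m)_+/16$.

Condition on the variables not covered by $\mathcal M$. The integral then factorizes over $\mathcal M$. For an edge of $\mathcal M$, no other factor contains both of its endpoints. Apply \eqref{eq:single}, with $F_1$ and $F_2$ the products of the three other factors at each endpoint. By H\"older's inequality with exponent $6$ and \eqref{eq:mom}, we gain $Cn^{-1/2}$. Each of the six factors is replaced by $\|A_ix_u\|/\sqrt n$ or $\|A_i^\top x_u\|/\sqrt n$, where $u$ is its other endpoint. These functions have bounded $L^4$ norms. From now on, take absolute values of all factors.

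\emph{Step 2: shared paths.} Mark vertex $1$, all endpoints of unshared or special edges of either cycle, and all neighbors of endpoints of $\mathcal M$. At most $10(b+m)+1$ vertices are marked. The unmarked vertices are the interior vertices of paths in the first cycle that join marked vertices not covered by $\mathcal M$. There are at most as many such paths as marked vertices.

Since $A$ is symmetric, each step of such a path carries the kernel $|W_A|^2$. Integrating the interior of a path with $\ell\ge2$ steps and endpoints $x,x'$ gives at most
\[
\rho^{\ell-2}\,\big\||W_A(x,\cdot)|^2\big\|_2\,\big\||W_A(\cdot,x')|^2\big\|_2\le C\rho^{\ell-2}\,\frac{\|x\|^2}{n}\,\frac{\|x'\|^2}{n}.
\]
The sum of $\ell-2$ over all paths is at least $j$ minus twice the number of marked vertices.

\emph{Step 3: the remaining vertices.} Regard $\|x\|^2/n$ as two factors $\|x\|/\sqrt n$. Each remaining variable now occurs in at most four factors, and each factor has bounded $L^4$ norm. Finner's inequality bounds the remaining integral by $C^{b+m+1}$. This proves \eqref{eq:t}.

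Finally, $Cj^2n^{-1/32}\to0$. Summing \eqref{eq:t} over $\pi$ in \eqref{eq:perm} gives at most $(Cj)^{2m+2}\rho^j$.
\end{proof}

\subsection{Expansion of the estimators}

Define
\[
\psi_j^\ep(x_1,\ldots,x_j)=v_\ep^\top D_1Q_\ep D_2\cdots Q_\ep D_jv_\ep .
\]
For $f=\alpha$, put $\psi_j=\psi_j^0$ and $N=\Pi$. For $f=\theta$, put $\psi_j=\partial_\ep\psi_j^\ep|_{\ep=0}$ and take $N$ from Theorem \ref{t:proj}. In both cases $\psi_1=\tr(ND_1)$. In the correlation case, subtract $\sum_i(NR)_{ii}\{x_1(i)^2-1\}$ from $\psi_1$. For $A\subset\{1,\ldots,n\}$ let
\[
U_j(A)=\frac{\sqrt n}{(|A|)_j}\dsum_{a_1,\ldots,a_j\in A}\psi_j(x_{a_1},\ldots,x_{a_j}),\qquad U_j=U_j(\{1,\ldots,n\}),\qquad V_j=\E U_j^2 .
\]
These $U$-statistics are degenerate. Hence different orders are orthogonal, and
\begin{equation}\label{eq:overlap}
\E\, U_j(A)U_j(A')=V_j\,\frac{(n)_j\,(|A\cap A'|)_j}{(|A|)_j\,(|A'|)_j}.
\end{equation}

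Fix $\rho\in(\rho_0,1)$ with $(1+\delta)\rho<1$; take $\delta=0$ if Theorem \ref{t:stud} is not needed. For $j\ge2$, $U_j/\sqrt n$ is a sum of at most $j+1$ terms $H$. Each has one special matrix of bounded Frobenius norm and at most one other special matrix, of bounded operator norm. Lemma \ref{l:cycle}, together with the nuclear norm bound for $j=1$, gives
\begin{equation}\label{eq:tail}
V_j\le Cj^8\rho^j,\qquad 1\le j\le\log^3n .
\end{equation}

Call $r_n$ \emph{negligible} if $\E[r_n^2\mathbf 1_{\mathcal E}]\to0$ for some events $\mathcal E$ of probability at least $1-n^{-c}$. The bounds below are uniform over all laws satisfying the assumptions with given constants. A weighted average of $O(\log n)$ such negligible terms is therefore negligible.

\begin{prop}\label{p:exp}
For each of the four targets, $\sqrt n(\widehat f-f)-\sum_{j\le k}U_j$ is negligible. The same is true of $\sqrt n(\widehat f(A)-f)-\sum_{j\le k}U_j(A)$, uniformly over deterministic $A$ with $|A|\ge n/(1+\delta)$.
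\end{prop}

\begin{proof}
The second assertion is the first with $n$ replaced by $|A|$. This multiplies $\rho_n$ by at most $1+\delta$, so A4 still holds. We prove the first.

\emph{Step 1: an exact formula.} Let $G(z)=(zI-\Sigma)^{-1}$. Substitute $x_ax_a^\top=\Sigma+D_a$ in $M_l$ and collect the terms with $j$ factors $D$. The powers of $\Sigma$ between these factors are generated by the expansion of $G(z)$ at infinity. Hence, for any polynomial $h$ and matrix $B_0$,
\begin{equation}\label{eq:hoef}
\tr(B_0M[h])=\tr\{B_0h(\Sigma)\}+\sum_{j=1}^{\deg h}\frac1{2\pi i}\oint h(z)\,H(G,\ldots,G,GB_0G)\,dz .
\end{equation}
The contour surrounds the spectrum of $\Sigma$, and $H$ has $j$ arguments.

Rescale $g$ so that $g(\alpha)=1$, which does not change the estimators. We use three choices of $(h,B_0)$:
\[
\text{(a) } (g,\,I),\qquad \text{(b) } ((z-\alpha)g,\,I),\qquad \text{(c) } (g,\,B-\theta I).
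\]
Then $\widehat\alpha-\alpha$ is the ratio of (b) to (a), and $\widehat\theta-\theta$ is the ratio of (c) to (a).

\emph{Step 2: contours.} Let $\eta\in(0,d/2)$. For $|z|\ge\alpha-\eta$ and $i>s$,
\[
|z-\alpha_i|\ge(1-\eta/d)(\alpha-\alpha_i).
\]
By Lemma \ref{l:rho}(a), adding a bounded matrix of bounded rank to a bounded matrix changes $\varrho$ by $O(n^{-1/2})$. By Lemma \ref{l:rho}(b), we can therefore fix $\eta$ so small that
\[
\varrho\Big(\sum_{i>s}\frac{v_iv_i^\top}{z-\alpha_i}\Big)\le\frac{\rho_0+\rho}2\qquad\text{for }|z|\ge\alpha-\eta .
\]
Use the circles
\[
\Gamma_0=\{|z|=\alpha-\eta\},\qquad \Gamma_r=\{|z-\alpha_r|=\eta_0\}\quad(1\le r<s),\qquad \Gamma_s=\{|z-\alpha|=1/k\}.
\]
On $\Gamma_0,\ldots,\Gamma_{s-1}$ we have $\|G\|\le C$ and $\varrho(G)\le\rho$. On $\Gamma_s$ the same bounds hold for $Q(z)=G(z)-\Pi/(z-\alpha)$. This function is analytic inside $\Gamma_s$, and $Q(\alpha)=Q$.

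If $s=1$, then $|\chi(z)/\chi(\alpha)|\le1-c$ on $\Gamma_0$. If $s>1$, this ratio is at most $C(1-\eta/\alpha)^{\ell_0}$ on $\Gamma_0$, and at most $C(\ell_0)\eta_0$ on $\Gamma_1,\ldots,\Gamma_{s-1}$. Both bounds are below $1/2$ when $\ell_0$ is large and then $\eta_0$ is small. For large $C_1$ it follows that $|g|\le n^{-10}$ on and inside $\Gamma_0,\ldots,\Gamma_{s-1}$. Also $|g|\le C$ on $\Gamma_s$.

The deterministic term of \eqref{eq:hoef} is thus $1$, $0$ and $0$ in the three cases, up to $O(n^{-9})$. By Lemma \ref{l:cycle}, and the nuclear norm bound for $j=1$, the circles other than $\Gamma_s$ contribute $O(n^{-9})$ in $L^2$.

\emph{Step 3: the pole.} On $\Gamma_s$, split each $G$ as $Q(z)+\Pi/(z-\alpha)$. Split the last argument as
\[
GB_0G=Q(z)B_0Q(z)+\bigg\{\frac{\Pi B_0\Pi}{(z-\alpha)^2}+\frac{\Pi B_0Q(z)+Q(z)B_0\Pi}{z-\alpha}\bigg\}.
\]
Call $\Pi/(z-\alpha)$ and the expression in braces \emph{singular}. They have rank at most three and Frobenius norm at most $Ck^2$. Expand $H$ by multilinearity, and let $r$ be the number of singular arguments.

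Terms with $r=0$ are analytic and integrate to zero. For $r\ge2$ there are at most $j^r$ terms, each with at most $r+1$ special matrices. By Lemma \ref{l:cycle}, their total $L^2$ norm is at most
\[
\sum_{j\le\deg h}\ \sum_{r\ge2}j^r(Cj)^{r+2}\big(Ck^2/\sqrt n\big)^r=O(n^{-1}\log^Cn).
\]
The terms with $r=1$ are treated case by case.
\begin{itemize}
\item In case (a), the same bound gives $O(n^{-1/2}\log^Cn)$ in $L^2$.
\item In case (b), the zero of $h$ at $\alpha$ removes every simple pole. The only remaining residue comes from $\Pi/(z-\alpha)^2$ in the last argument. It equals $H(Q,\ldots,Q,\Pi)=U_j/\sqrt n$.
\item In case (c), $\Pi B_0\Pi=0$, so all poles are simple. One residue is $H(Q,\ldots,Q,N)$. The other $j-1$ have $QB_0Q$ in the last argument and $\Pi$ in one other. After cyclic relabeling these are exactly the terms of $\partial_\ep\psi_j^\ep|_{\ep=0}$, so they sum to $U_j/\sqrt n$.
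\end{itemize}
The orders $j>k$ are negligible by \eqref{eq:tail}. The denominator (a) is within $n^{-1/4}$ of $1$ with probability at least $1-n^{-1/3}$. This proves the covariance case.

\emph{Step 4: normalization.} The correlation estimators are scale invariant, so assume $\Sigma=R$. Let $I+\Delta_l$ be the diagonal matrix of mean squares over $F_l$, and put $T_l=(I+\Delta_l)^{-1/2}$. Rosenthal's inequality and a union bound give
\[
\Pr(\|\Delta_l\|>t)\le Cn\,|F_l|^{-\nu/4}t^{-\nu/2}.
\]
Since $\nu>8$, we have $\max_l\|\Delta_l\|\le n^{-1/4-c}$ with probability at least $1-n^{-c}$.

Fix $l$ and condition on a fold $F_l$ satisfying this bound. The other observations, multiplied by $T_l$, are independent with covariance $T_lRT_l$. By A3 and standard perturbation theory, $\alpha$, $v$ and $Q$ are twice differentiable functions of the matrix near $R$, with dimension-free bounds in operator norm. With Lemma \ref{l:rho}(a), it follows that the rescaled law satisfies A1--A4 with constants changed by $o(1)$. The choices in Step 2 remain valid, so the covariance case applies conditionally.

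In terms of the original observations, the kernels $\psi_j$ of the rescaled law are built from vectors and matrices that differ from the original ones by $O(\|\Delta_l\|)$ in norm. For fixed $j$, multilinearity and Lemma \ref{l:cycle} show that the corresponding $U$-statistic changes by $o(1)$ in $L^2$. By \eqref{eq:overlap}, restoring the omitted fold also changes it by $o(1)$. The tail in $j$ is uniformly small by \eqref{eq:tail}. So if $\widehat f_l$ is the estimate from fold $l$, then $\sqrt n\{\widehat f_l-f(T_lRT_l)\}$ equals the covariance-case sum $\sum_{j\le k}U_j$ up to a negligible term.

Finally, the gradient of $f$ at $R$ is $N$, and
\[
T_lRT_l=R-\tfrac12(\Delta_lR+R\Delta_l)+O(\|\Delta_l\|^2).
\]
Hence
\[
f(T_lRT_l)=f(R)-\sum_i(NR)_{ii}(\Delta_l)_{ii}+O(n^{-1/2-2c}).
\]
Averaging with weights $|F_l|/n$ turns the linear term into the full-sample mean of the correction to $\psi_1$.
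\end{proof}

\subsection{Proof of Theorems \ref{t:spike} and \ref{t:proj}}

For fixed $j\ge2$, a \emph{chain} of order $j$ is a function
\[
\widetilde h=(u^\top x_1)\,W_{A_1}(x_1,x_2)\cdots W_{A_{j-1}}(x_{j-1},x_j)\,(x_j^\top u'),
\]
with real vectors and matrices of bounded norm. Its centered version is $h=\prod_i(1-\E_{x_i})\widetilde h$. A centered chain of order one is any centered function with bounded $L^4$ norm.

Then $n^{-(j-1)/2}\psi_j$ is a finite sum of centered chains. For the correlation correction to $\psi_1$, this uses $\sum_i|(NR)_{ii}|\le C$.

Finner's inequality and \eqref{eq:mom} give $\|\widetilde h\|_4\le C$. Integrating one variable replaces two adjacent factors by $x^\top A_i\Sigma A_{i+1}x'/n$, or at an end by a factor such as $u^\top\Sigma A_1x/\sqrt n$. These have $L^8$ norm $O(n^{-1/2})$. Therefore
\begin{equation}\label{eq:center}
\|h-\widetilde h\|_4=O(n^{-1/2}),\qquad j\ge2 .
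\end{equation}

\begin{lem}\label{l:wick}
For $t=1,\ldots,4$, let $Z_t=\sum^*_ac_t(a)h_t(x_{a_1},\ldots,x_{a_{j_t}})$. Here $h_t$ is a centered chain of fixed order $j_t$, and the deterministic weights satisfy $|c_t|\le Cn^{-j_t/2}$. Then
\[
\E Z_1Z_2Z_3Z_4=\E Z_1Z_2\,\E Z_3Z_4+\E Z_1Z_3\,\E Z_2Z_4+\E Z_1Z_4\,\E Z_2Z_3+O(n^{-1/2}).
\]
\end{lem}

\begin{proof}
Expand the product. Each expectation is bounded, and it vanishes if some index occurs only once. Patterns in which an index occurs at least three times have at most $(\sum_tj_t-1)/2$ distinct indices, so they contribute $O(n^{-1/2})$.

Suppose then that every index occurs in exactly two chains. By \eqref{eq:center}, we may use the uncentered chains for orders at least two. Call two consecutive indices of a chain an edge.

If some edge occurs in only one chain, apply \eqref{eq:single} to it, as in Step 1 of Lemma \ref{l:cycle}. When an order-one function occurs at an endpoint, use H\"older's inequality with exponent $4$ there. Finner's inequality bounds what remains, so the expectation is $O(n^{-1/2})$.

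Otherwise every edge occurs twice. Following the edges of a chain, we see that all of its indices are shared with one and the same other chain. The four chains thus form two pairs, with equal index sets within each pair. These patterns give the three products of covariances. Index collisions between the two pairs account for an error $O(n^{-1})$.
\end{proof}

Fix $J$ and pass to a subsequence along which every $V_j$ converges. Discard the $U_j$ with $V_j\to0$. Lemma \ref{l:wick} gives $\E U_j^4-3V_j^2\to0$ for the others. By symmetry, each observation accounts for a fraction $j/n$ of $V_j$. The de Jong theorem shows that $\sum_{j\le J}U_j$ is asymptotically $N(0,\sum_{j\le J}V_j)$. Letting $J\to\infty$ and using \eqref{eq:tail} and Proposition \ref{p:exp}, we find that $\sqrt n(\widehat f-f)$ is asymptotically $N(0,\sum_{j\le k}V_j)$.

It remains to identify the variance. The term $V_1=\Var\,\psi_1$ is the first term in each theorem. For fixed $j\ge2$, let $h^\ep=n^{-(j-1)/2}\psi_j^\ep$. The covariance of the $U$-statistics built from $\psi_j^\ep$ and $\psi_j^{\ep'}$ is
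\[
\frac{n^j}{(n)_j}\sum_\pi\E\big[h^\ep\,(h^{\ep'}\circ\pi)\big].
\]
Every permutation except the identity and the reversal leaves an unshared edge, and so contributes $O(n^{-1/2})$. By \eqref{eq:center}, the covariance is
\[
2\big\langle\phi_{\ep\ep'},\K_{\ep\ep'}^{\,j-1}\phi_{\ep\ep'}\big\rangle+O(n^{-1/2}),
\]
uniformly for $|\ep|,|\ep'|\le1$. Both sides are polynomials of bounded degree, so the relation may be differentiated. By \eqref{eq:mom} and A4, $\|\K_{\ep\ep'}\|\le\rho$ for all sufficiently small complex $\ep,\ep'$. The series over $j$ can therefore be summed and differentiated term by term. This gives both variance formulas. \qed

\subsection{Proof of Theorem \ref{t:stud}}

Put $W(u)=\sum_{j\le k}V_j(u^j-1)$. We first show that
\begin{equation}\label{eq:lln}
\max_{t\le L}\bigg|\frac1L\sum_{b\le t}\{Y_b-W(u_b)\}\bigg|\to0\quad\text{in probability}.
\end{equation}
Fix $J$ and let $Z_b=\sum_{j\le J}\{U_j(A_b)-U_j\}$. By \eqref{eq:overlap}, uniformly in $b$,
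\[
\E Z_b^2=\sum_{j\le J}V_j(u_b^j-1)+o(1).
\]
With probability tending to one, $|A_b\cap A_{b'}|=|A_b||A_{b'}|/n+O(n^{2/3})$ for all $b\ne b'$. Condition on such subsets. Then \eqref{eq:overlap} gives $\E Z_bZ_{b'}=o(1)$. Lemma \ref{l:wick} gives $\E Z_b^4\le C$ and $\mathrm{Cov}(Z_b^2,Z_{b'}^2)=o(1)$.

By Chebyshev's inequality, $L^{-1}\sum_{b\le\lambda L}(Z_b^2-\E Z_b^2)\to0$ in probability for each $\lambda\in[0,1]$. The convergence is uniform in $\lambda$, because $Z_b^2\ge0$ and $\E Z_b^2\le C$.

By Proposition \ref{p:exp}, \eqref{eq:overlap} and \eqref{eq:tail}, the difference $\sqrt n\{\widehat f(A_b)-\widehat f\}-Z_b$ is the sum of a negligible term and a term with second moment at most $C\sum_{j>J}j^8\{(1+\delta)\rho\}^j$. The Cauchy--Schwarz inequality and $J\to\infty$ now give \eqref{eq:lln}.

Taking $c_j=V_j$ in \eqref{eq:lp} shows that its minimum tends to zero in probability. Pass to a subsequence along which $V_j\to V_j^\infty$ for every $j$, and along which both this minimum and \eqref{eq:lln} tend to zero almost surely.

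Take $t=L$ in \eqref{eq:lp} and keep only the terms with $b\ge L/2$. Since all $\widehat c_j$ are nonnegative, we obtain
\[
0\le\widehat c_j\le C(1+\delta/2)^{-j}.
\]
Let $(c_j)$ be any coordinatewise limit point of $(\widehat c_j)$. Dominated convergence gives
\[
\int_1^w\sum_{j\ge1}(c_j-V_j^\infty)(u^j-1)\,du=0,\qquad 1<w<1+\delta/2 .
\]
The power series $\sum_{j\ge1}(c_j-V_j^\infty)u^j$ is thus constant on an interval inside its disc of convergence. Hence $c_j=V_j^\infty$ for all $j$. Dominated convergence once more gives $\widehat\sigma^2\to\sum_jV_j^\infty=\lim\sigma^2$. The second assertion follows from Slutsky's theorem. \qed

\subsection{Proof of Theorem \ref{t:lower}}

Work in the basis $(e_i)$, in which $\Sigma$ is diagonal. Put $a=\alpha+\eta$ and $G=(aI-\Sigma)^{-1}=\diag(r_i)$. Constants may now depend on $\eta$. Define
\[
y(\xi)=n^{-1/2}\big(r_iw_i(\xi)\big)_{i\le p},\qquad \bar\rho=\big\|\E\,y(\xi)y(\xi)^\top\big\|.
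\]
The vector $y(\xi)$ is bounded, and $\bar\rho$ is also the norm of the operator with kernel $y(\xi)^\top y(\xi')$. The argument for \eqref{eq:latent}, applied to $G$, gives $\bar\rho=\varrho(G)+o(1)$. Lemma \ref{l:rho} gives
\[
(1+\eta/d)^{-2}\rho_n-o(1)\le\varrho(G)\le\rho_n+o(1).
\]
For small $\eta$, therefore, $\bar\rho\ge1+c$.

Let $P_\tau$ be the law of $x+\omega\mu_\tau(\xi)$, where $\omega$ is an independent random sign and
\[
\mu_\tau(\xi)=(n\bar\rho)^{-1/2}\big(\tau_i\sqrt{r_i}\,w_i(\xi)\big)_{i\le p}.
\]

\emph{Part (1).} The vector $\mu_\tau$ is bounded, so A1 holds. The covariance matrix is $\Sigma_\tau=\Sigma+\E\mu_\tau\mu_\tau^\top$. The matrix $G^{1/2}(\E\mu_\tau\mu_\tau^\top)G^{1/2}$ is conjugate, by $\diag(\tau)$, to $\E yy^\top/\bar\rho$. It has norm exactly one, so the largest eigenvalue of $\Sigma_\tau$ is $a$.

The kernel $y(\xi)^\top y(\xi')$ lies between two positive constants. Its top unit eigenfunction $\zeta$ is therefore positive and bounded, and the kernel $y(\xi)^\top y(\xi')-c\,\zeta(\xi)\zeta(\xi')$ is nonnegative. By Schur's test the latter has norm at most $\bar\rho-c$. Hence $\E\mu_\tau\mu_\tau^\top\preceq(1-c)(aI-\Sigma)$ on a subspace of codimension one. The second eigenvalue of $\Sigma_\tau$ is then at most $a-c\eta$, which is A3.

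Let $\Pi_\tau$ be the top projector of $\Sigma_\tau$. The matrix $Q$ for $P_\tau$ equals
\[
(aI-\Sigma_\tau+a\Pi_\tau)^{-1}-\Pi_\tau/a .
\]
By the resolvent identity, it differs from $G$ by $O(1)$ in Frobenius norm. Adding the bounded vectors $\omega\mu_\tau$ changes the bilinear form in \eqref{eq:K} by $O(1)$ in $L^4$. The operator \eqref{eq:K} for $P_\tau$ thus has norm $\varrho(G)+O(n^{-1/2})\le\rho_n+o(1)$.

\emph{Part (2).} Reveal the latent variables $\xi_1,\ldots,\xi_n$, which have the same law under all hypotheses. Given $\xi$, the single-observation likelihood ratios of $P_\tau$ and $P_{\tau'}$ with respect to $P$ have inner product
\[
\cosh\big(\mu_\tau^\top\diag(w_i)^{-1}\mu_{\tau'}\big)=\cosh\bigg(\frac{(\tau\circ\tau')^\top y(\xi)}{\sqrt n\,\bar\rho}\bigg).
\]
Put $\Lambda=(n\bar\rho^2)^{-1}\sum_{b\le n}y(\xi_b)y(\xi_b)^\top$. Then $\tr\Lambda\le C$ and $\E\|\Lambda-\E\Lambda\|_F^2\le C/n$. Since $\|\E\Lambda\|=1/\bar\rho$, we have $\|\Lambda\|\le1-c$ with probability tending to one.

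On this event, use $\cosh t\le e^{t^2/2}$ twice, with $Z\sim N(0,I_p)$. The conditional second moment of the mixture likelihood ratio is at most
\[
\E_\tau e^{\tau^\top\Lambda\tau/2}=\E_Z\E_\tau e^{\tau^\top\Lambda^{1/2}Z}\le\E_Ze^{Z^\top\Lambda Z/2}=\det(I-\Lambda)^{-1/2}\le C .
\]
The Cauchy--Schwarz inequality gives contiguity. If $T_n$ is consistent under $P$, then $|T_n-\alpha|<\eta/2$ with probability tending to one under the mixture as well. This proves the assertion about $T_n$.

For the correlation statement, let $e$ be a unit vector of the original coordinate basis, and let $\tau$ be uniform. Khintchine's inequality gives $\E_\tau\E_\xi(e^\top\mu_\tau)^4\le Cn^{-2}$. By a union bound, $\|\diag(\Sigma_\tau)-I\|\le n^{-1/4}$ for all but a vanishing fraction of the $\tau$. For these $\tau$ the leading correlation spike is $\alpha+\eta+o(1)$, and the same argument applies. \qed

\end{document}
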